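\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\I}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Carleson measures on the polydisc]{Carleson measures for Hardy spaces of the polydisc depend on the exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $d\ge2$ no two of the Hardy spaces $H^p(\D^d)$, $0<p<\infty$, have the same Carleson measures. This answers a question of Chalmoukis and Dayan. We find all the sets of exponents for which a measure, or a sequence, can be Carleson. For $1<p<2$ we prove that no geometric or capacitary condition of the form $\mu(E)\le C\gamma(E)$ describes the Carleson measures. We also settle the remaining range $2<p<4$ of the Shapiro--Shields problem in the polydisc: for every $p>2$, simply interpolating sequences are universally interpolating.
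\end{abstract}
\maketitle

\section{Introduction}

Write $\D^d$ for the unit polydisc of $\mathbb C^d$ and $|E|$ for the normalized Lebesgue measure of a subset $E$ of the torus $\T^d$. For $0<p<\infty$, a holomorphic function $f$ on $\D^d$ is in the Hardy space $H^p=H^p(\D^d)$ when
\[
\|f\|_p^p=\sup_{0<r<1}\int_{\T^d}|f(r\,\cdot)|^p<\infty .
\]
To a positive Borel measure $\mu$ on $\D^d$ we attach
\[
C_p(\mu)=\sup_{\|f\|_p\le1}\int_{\D^d}|f|^p\,d\mu,\qquad
\I(\mu)=\{p\in(0,\infty): C_p(\mu)<\infty\},
\]
and we call $\mu$ a \emph{Carleson measure for $H^p$} if $p\in\I(\mu)$.

For $d=1$ these measures are described by the box condition of L.~Carleson \cite{C62}, in which $p$ does not appear. Carleson \cite{C74} later found that the corresponding condition on rectangles is too weak in the bidisc, and S.-Y.~A.~Chang \cite{Ch} replaced rectangles by open sets. For $z\in\D$ let $I_z$ be the open arc of measure $1-|z|^2$ centred at $z/|z|$, with $I_0=\T$. For $z\in\D^d$ put $R_z=I_{z_1}\times\dots\times I_{z_d}$, and let $T(\Omega)=\{z: R_z\subset\Omega\}$. Chang's condition reads
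\begin{equation}\label{chang}
[\mu]:=\sup\Bigl\{\frac{\mu(T(\Omega))}{|\Omega|}:\ \emptyset\ne\Omega\subset\T^d\text{ open}\Bigr\}<\infty .
\end{equation}
It characterizes the Carleson measures for the Hardy spaces of separately harmonic functions when $1<p<\infty$, and it implies $\I(\mu)=(0,\infty)$.

Condition \eqref{chang} has often been quoted as necessary in the holomorphic case too. N.~Chalmoukis and A.~Dayan \cite{CD} pointed out that they knew of no proof. They asked whether it is necessary, and whether the Carleson measures for $H^p(\D^d)$ are the same for all $p\ge1$.

Their questions arose from interpolation. A sequence $\Lambda\subset\D^d$ is a \emph{Carleson sequence} for $H^p$ if $\mu_\Lambda=\sum_{\lambda\in\Lambda}|R_\lambda|\delta_\lambda$ is a Carleson measure for $H^p$. It is \emph{simply interpolating} if every element of $L^p(\mu_\Lambda)$ is the restriction of a function in $H^p$, and \emph{universally interpolating} if it has both properties. H.~S.~Shapiro and A.~L.~Shields \cite{SS} proved that in the disc simple interpolation implies universal interpolation. In the polydisc, N.~Varopoulos \cite{V} showed that interpolating sequences for $H^\infty$ satisfy \eqref{chang}. The results closest to ours are the following ones from \cite{CD}. Part (ii) rests on a theorem of E.~Amar \cite{A}.

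\begin{thma}
Let $d\ge2$.
\begin{itemize}
\item[(i)] If $1<p<q<\infty$ and $p\in\I(\mu)$, then $q\in\I(\mu)$.
\item[(ii)] If $4\le p<\infty$, every simply interpolating sequence for $H^p$ is universally interpolating.
\item[(iii)] If $1\le p\le2$, some simply interpolating sequence for $H^p$ is not universally interpolating.
\end{itemize}
\end{thma}

The range $2<p<4$ was left open in \cite{CD}. We settle this case together with the two questions above. Our main result shows that the class of Carleson measures increases strictly with $p$.

\begin{theorem}\label{main}
Let $d\ge2$.
\begin{itemize}
\item[(i)] The sets of the form $\I(\mu)$ are exactly the empty set, the half-lines $[p_0,\infty)$ with $p_0>0$, and the half-lines $(p_0,\infty)$ with $p_0\ge0$.
\item[(ii)] The quantities $[\mu]$ and $\sup_{p>0}C_p(\mu)$ are comparable, with constants depending only on $d$. However, there is a measure with $\I(\mu)=(0,\infty)$ and $[\mu]=\infty$.
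\end{itemize}
\end{theorem}

One could hope to repair \eqref{chang} by changing the test sets, or by using a capacity that depends on $p$. Capacities do describe the Carleson measures for the Dirichlet space of the disc \cite{St} and of the bidisc \cite{AMPS}. For $1<p<2$ no such repair exists. In the next statement, a set that is not to be tested is given the value $\infty$.

\begin{theorem}\label{noset}
Let $d\ge2$ and $1<p<2$, and let $\gamma$ be any function from the Borel subsets of $\D^d$ to $[0,\infty]$. Suppose that each Carleson measure $\mu$ for $H^p$ satisfies, for some $C=C(\mu)>0$,
\begin{equation}\label{setcond}
\mu(E)\le C\gamma(E)\qquad\text{for all Borel sets }E\subset\D^d.
\end{equation}
Then \eqref{setcond} is also satisfied by a finite measure which is not Carleson for $H^p$.
\end{theorem}

For sequences the picture is different, and it changes at $p=2$.

\begin{theorem}\label{seq}
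Let $d\ge2$.
\begin{itemize}
\item[(i)] If $0<p<2$, then $\Lambda$ is a Carleson sequence for $H^p$ if and only if $[\mu_\Lambda]<\infty$.
\item[(ii)] If $2\le p_0<\infty$, each of the sets $[p_0,\infty)$ and $(p_0,\infty)$ equals $\I(\mu_\Lambda)$ for some $\Lambda$.
\item[(iii)] If $2<p<\infty$ and $\Lambda$ is simply interpolating for $H^p$, then $[\mu_\Lambda]<\infty$. In particular, $\Lambda$ is universally interpolating for $H^p$.
\end{itemize}
\end{theorem}

Thus, for $1\le p<\infty$, the Shapiro--Shields theorem holds in the polydisc exactly when $p>2$.

One step of our approach has a parallel in the work of Chalmoukis and G.~Nikolaidis \cite{CN} on generalized integration operators. They observe that the terms in which a derivative falls on the argument are bounded under a hypothesis weaker than the expected one. These terms can be subtracted, and a single principal term decides boundedness. Proposition \ref{split} is a splitting of this kind for a Carleson embedding, with martingale increments in place of derivatives. We then arrange that on holomorphic functions the principal term has a prescribed small norm $\kappa$, up to constants, in every $L^p$ with $1<p<\infty$. The Carleson constant is then about $\kappa^p$, and this is the source of the dependence on $p$. Our necessary conditions use the other ingredient of \cite{CN}, which goes back to D.~Luecking \cite{Lu}: random sums of kernels, measured in tent sequence spaces.

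Two further ideas are borrowed. Our rectangles form a variant of the configuration in \cite{C74}; see also \cite{T}. The use of rapidly increasing frequencies, so that the Riesz projection acts on a martingale term by term, follows J.~Bourgain \cite{B}.

We do not know whether Theorem \ref{noset} holds for $p\le1$ or for $p\ge2$.

Below, $A\lesssim B$ stands for $A\le CB$ with $C$ depending only on $d$ and on the exponents involved, and $A\cong B$ stands for $A\lesssim B\lesssim A$. Integrals with no measure indicated are taken with respect to Lebesgue measure.

\section{Preliminaries}

\subsection{Maximal functions and kernels}
Let $M$ be the strong maximal operator on $\T^d$, $P[u]$ the Poisson integral of $u$, and $\av{u}_R$ the mean of $u$ over $R$. For $\lambda\in\D^d$ put
\[
k_\lambda(z)=\prod_{i=1}^d\frac{1-|\lambda_i|^2}{1-\overline{\lambda_i}z_i}.
\]
This function has no zeros, $k_\lambda(\lambda)=1$, and on $\T^d$ the Poisson kernel at $\lambda$ is $|k_\lambda|^2/|R_\lambda|$. We use the standard estimates
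\begin{equation}\label{poisson}
|k_\lambda|\lesssim M\one_{R_\lambda}\ \text{ on }\T^d,\qquad
|P[u](\lambda)|\lesssim\inf_{R_\lambda}Mu,\qquad
|f|^{p/2}\le P[|f|^{p/2}]\quad(f\in H^p).
\end{equation}
The vector-valued maximal theorem \cite{FS} holds for $M$ by iteration. Let $r>0$ and $b>\max\{1/2,1/r\}$. Applying that theorem in $L^{rb}(\ell^{2b})$ to the functions $|c_j|^{1/b}\one_{E_j}$ gives
\begin{equation}\label{FS}
\Bigl\|\Bigl(\sum_j|c_j|^2(M\one_{E_j})^{2b}\Bigr)^{1/2}\Bigr\|_r
\lesssim\Bigl\|\Bigl(\sum_j|c_j|^2\one_{E_j}\Bigr)^{1/2}\Bigr\|_r .
\end{equation}
The same is true on $\mathbb R^d$.

The symbols $\epsilon_j$ denote independent random variables, uniformly distributed on $\T$, and $\EE$ is their expectation. Subharmonicity and H\"older's inequality give, respectively,
\begin{equation}\label{random}
\EE\Bigl|\sum_j\epsilon_jc_j\Bigr|^r\ge\max_j|c_j|^r\quad(r>0),\qquad
\EE\Bigl|\sum_j\epsilon_jc_j\Bigr|^r\le\Bigl(\sum_j|c_j|^2\Bigr)^{r/2}\quad(0<r\le2).
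\end{equation}

We also need the inequalities of Burkholder and Stein in $L^q(\ell^p)$, $1<p,q<\infty$. If $E_i$ are the conditional expectations of a filtration and $d_i$ are martingale differences, then
\begin{equation}\label{BS}
\Bigl\|\sum_id_i\Bigr\|\cong\Bigl\|\Bigl(\sum_i|d_i|^2\Bigr)^{1/2}\Bigr\|,\qquad
\Bigl\|\Bigl(\sum_i|E_iu_i|^2\Bigr)^{1/2}\Bigr\|\lesssim\Bigl\|\Bigl(\sum_i|u_i|^2\Bigr)^{1/2}\Bigr\| .
\end{equation}
The square functions are formed coordinatewise. These estimates follow from the UMD property of $\ell^p$ and the Kahane--Khinchine inequalities; see \cite[Chapter 4]{HNVW}.

\subsection{Tent sequence spaces}
The next lemma is a form of the known interpolation property of product Hardy spaces; compare \cite{Lin}. We include a proof that covers all positive exponents.

\begin{lemma}\label{interp}
If $0<s<p<q<\infty$ and $p=(1-\theta)s+\theta q$, then
$C_p(\mu)\lesssim C_s(\mu)^{1-\theta}C_q(\mu)^\theta$.
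\end{lemma}

\begin{proof}
For a sequence $c$ indexed by dyadic intervals, or by dyadic rectangles, put $S(c)=(\sum_R|c_R|^2\one_R)^{1/2}$. Let $t^r$ be the space defined by $\|S(c)\|_r<\infty$. By \cite[Theorem 2.2]{FJ}, the identity of the real Hardy space $\dot F^{0,2}_r(\mathbb R)$ factors through $t^r$, by bounded maps that do not depend on $r\in(0,\infty)$. The Riesz projection is bounded on this space, so the same holds for the Hardy space $H^r(\mathbb C_+)$ of the upper half-plane.

Let $\omega(w)=(w-i)/(w+i)$ and fix an integer $N\ge2/s$. For $r\ge s$ the maps $f\mapsto((1-z)^Nf)\circ\omega$ and $F\mapsto F\circ\omega^{-1}$ are bounded from $H^r(\D)$ to $H^r(\mathbb C_+)$ and back. Hence multiplication by $(1-z)^N$ on $H^r(\D)$ factors through $t^r$, and so does multiplication by $(1+z)^N$. These polynomials are coprime. By B\'ezout's identity there are maps $A\colon H^r(\D)\to t^r$ and $B\colon t^r\to H^r(\D)$, bounded for all $r\ge s$, such that $BA$ is the identity. Here $t^r$ is built on two disjoint copies of $\mathbb R$.

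By Kahane's inequality, $A$ and $B$ have bounded $\ell^2$-valued extensions. We apply them in one variable at a time and use Fubini's theorem. This gives the same factorization for $H^r(\D^d)$, with rectangles in place of intervals. We keep the names $A$ and $B$.

Let $c$ be finitely supported, let $a,\tau>0$, and set $U=\{S(c)>a\tau\}$. Write $c=c'+c''$, where $c'$ retains the rectangles with $|R\cap U|>|R|/2$. For these, $\one_R\le2M\one_{R\cap U}$, and for the others $\one_R\le2M\one_{R\setminus U}$. By \eqref{FS},
\[
\|Bc'\|_s^s\lesssim\int_US(c)^s,\qquad \|Bc''\|_q^q\lesssim\int_{U^c}S(c)^q .
\]
Therefore
\[
\mu(|Bc|>2\tau)\lesssim C_s(\mu)\tau^{-s}\int_US(c)^s+C_q(\mu)\tau^{-q}\int_{U^c}S(c)^q .
\]
Integration against $\tau^{p-1}d\tau$ yields
\[
\int|Bc|^p\,d\mu\lesssim\bigl(C_s(\mu)a^{s-p}+C_q(\mu)a^{q-p}\bigr)\|S(c)\|_p^p .
\]
By Fatou's lemma this extends to all $c\in t^p$. We may assume that $C_s(\mu)$ and $C_q(\mu)$ are finite and positive. Take $c=Af$ and $a^{q-s}=C_s(\mu)/C_q(\mu)$.
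\end{proof}

\subsection{Two auxiliary lemmas}

\begin{lemma}\label{sparse}
Let $D_m\colon\mathcal H\to\mathcal H_m$ be finite rank operators between Hilbert spaces, with $\|D_m\|\le A$ and $\|D_mu\|\to0$ for every $u$. If each $m_i$ is large enough in terms of $m_0,\dots,m_{i-1}$, then
\[
\sum_i\|D_{m_i}u\|^2\le(A^2+1)\|u\|^2 .
\]
\end{lemma}

\begin{proof}
For fixed $m'$ we have $\|D_mD_{m'}^*\|\to0$, because $D_{m'}^*$ has finite rank. So we can require $\|D_{m_i}D_{m_j}^*\|\le4^{-i}$ for $j<i$. By the Schur test, the operator matrix $(D_{m_i}D_{m_j}^*)_{i,j}$ then has norm at most $A^2+1$.
\end{proof}

Let $\PP$ be the Riesz projection of $L^2(\T^2)$ onto $H^2(\D^2)$. It is bounded on $L^q$ for $1<q<\infty$. We call a function $g$ on $\T^2$ \emph{odd} if $g(-x,y)=g(x,-y)=-g(x,y)$.

\begin{lemma}\label{sign}
Let $0\le\kappa\le1/36$ and $\eta>0$. For all large $L$ there are odd functions $h,\phi$ on $\T^2$, constant on the dyadic squares of side $2^{-L}$, such that $h$ takes only the values $\pm1$ and
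\[
\kappa/2\le\|\phi\|_2\le\|\phi\|_\infty\le5\kappa,\qquad \|\PP h-\phi\|_2<\eta .
\]
\end{lemma}

\begin{proof}
Let $\chi(e^{i\theta})=1$ for $-\pi/2\le\theta<\pi/2$, and let $\chi=-1$ on the rest of $\T$. Put
\[
\beta(y)=\frac{y(1+\kappa y^2)}{y^2+\kappa},\qquad H(x,y)=\chi(x\beta(y)).
\]
On $\T$ we have $|\beta|=1$ and $\beta(-y)=-\beta(y)$. Thus $H$ is odd, and $\widehat H(k,l)=\widehat\chi(k)\widehat{\beta^k}(l)$ vanishes unless $k$ and $l$ are odd. Also $|\widehat\chi(k)|\le\widehat\chi(1)=2/\pi$.

If $\kappa=0$, then $\beta(y)=\bar y$ and $\PP H=0$. If $\kappa>0$, then $\beta$ is holomorphic for $|y|>\sqrt\kappa$, and $|\beta|\le3\sqrt\kappa$ on the circle $|y|=\kappa^{-1/2}$. Cauchy's estimate gives
\[
\sum_{k,l\ge1}|\widehat H(k,l)|\le\frac2\pi\sum_{k,l\ge1}(3\sqrt\kappa)^k\kappa^{l/2}\le5\kappa .
\]
Moreover $\widehat\beta(1)=\kappa$, so $\|\PP H\|_2\ge2\kappa/\pi$.

Define $h$ and $\phi$ on each dyadic square as the values of $H$ and $\PP H$ at its centre. The function $\PP H$ is continuous, and $H$ is continuous almost everywhere. Hence $h\to H$ and $\phi\to\PP H$ in $L^2$ as $L\to\infty$.
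\end{proof}

\subsection{A branching family of rectangles}\label{construction}
Fix an integer $n\ge1$ and a finite set $\K\subset(0,1/36]$. Let $V$ be the set of words $v$ in the letters $0,1$ of length $|v|\le2n$, including the empty word, and let $J=\#V$. Apply Lemma \ref{sign} with $\eta=2^{-n}/(4J)$ and a common $L$ to all $\kappa\in\K\cup\{0\}$. Call the resulting functions $h^\kappa,\phi^\kappa$. Note that $\phi^0=0$.

We shall use integers $1\le m_0<\dots<m_J$ and powers of two $N_0,\dots,N_{J-1}$ with
\[
2^{m_i}\le N_i,\qquad 2^LN_i\le2^{m_{i+1}} .
\]
Let $\F_i$ be the $\sigma$-algebra generated by the dyadic arcs of measure $2^{-m_i}$, and let $\F_\infty$ be the Borel $\sigma$-algebra of $\T$. Write $E_{i,j}$ for the conditional expectation on $\F_i\otimes\F_j$.

For $g\in L^2(\T^2)$ put $g_{ij}(x,y)=g(x^{N_i},y^{N_j})$. Then $E_{i,j}|g_{ij}|^2=\|g\|_2^2$. If $g$ is $h^\kappa$ or $\phi^\kappa$, then
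\begin{equation}\label{md}
g_{ij}\text{ is }\F_{i+1}\otimes\F_{j+1}\text{-measurable},\qquad E_{i,\infty}g_{ij}=E_{\infty,j}g_{ij}=0 .
\end{equation}
For an arc $I$ with centre $\zeta_I$ and for $0<t\le1$, put $z_I^t=(1-t|I|)^{1/2}\zeta_I$.

\begin{lemma}\label{scales}
The numbers $m_i,N_i$ can be chosen so that the following hold.
\begin{itemize}
\item[(a)] For $\kappa\in\K\cup\{0\}$, $0\le i,j<J$, and every $\F_i\otimes\F_j$-measurable function $a$,
\[
\|\PP(ah^\kappa_{ij})-a\phi^\kappa_{ij}\|_2\le2^{-n}J^{-1}\|a\|_2 .
\]
\item[(b)] For $t\in\{1,2^{-1},\dots,2^{-n}\}$ and $u\in L^2(\T)$, with the inner sum over dyadic arcs,
\[
\sum_i\sum_{|I|=2^{-m_i}}t|I|\,\bigl|P[u](z_I^t)-\av{u}_I\bigr|^2\lesssim\|u\|_2^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We show that (a) holds once each $N_i$ is large in terms of $m_i$, and that (b) holds once each $m_i$ is large in terms of the earlier ones. The numbers can then be chosen in the order $m_0,N_0,m_1,N_1,\dots$.

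(a) Take a partial sum $g$ of the Fourier series of $h^\kappa$ with $\|h^\kappa-g\|_2<\eta$. Replacing $h^\kappa$ by $g$ and $\phi^\kappa$ by $\PP g$ changes the left side by at most $3\eta\|a\|_2$. Each monomial $x^ky^l$ of $g$ has $k,l\neq0$.

Let $P_+$ be the Riesz projection on $\T$. On the finite dimensional space $L^2(\F_i)$, the contractions $a\mapsto P_+(ax^{kN_i})$ and $a\mapsto\one_{\{k>0\}}ax^{kN_i}$ differ by an operator whose norm tends to $0$ as $N_i\to\infty$. Take tensor products and sum over the monomials of $g$. For large $N_i$ and $N_j$ this gives $\|\PP(ag_{ij})-a(\PP g)_{ij}\|_2\le\eta\|a\|_2$.

(b) Uniformly in $x\in\T$, $m$ and $t$,
\[
\sum_{|I|=2^{-m}}|k_{z_I^t}(x)|^2\lesssim\sum_{|I|=2^{-m}}\frac{t^2|I|^2}{(t|I|+|x-\zeta_I|)^2}\lesssim1 .
\]
Since $|P[u]|^2\le P[|u|^2]$, it follows that
\begin{equation}\label{onegen}
\sum_{|I|=2^{-m}}t|I|\,|P[u](z_I^t)|^2\lesssim\|u\|_2^2 .
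\end{equation}
So the finite rank operators $D_m^tu=\bigl((t|I|)^{1/2}(P[u](z_I^t)-\av{u}_I)\bigr)_{|I|=2^{-m}}$ are uniformly bounded from $L^2$ to $\ell^2$. As $m\to\infty$ they tend to zero on continuous functions, and hence on all of $L^2$. Apply Lemma \ref{sparse} for each of the finitely many values of $t$.
\end{proof}

Order $V$ as in a dictionary, with $0<1$ and with each word preceding its extensions. Let $i(v)\in\{0,\dots,J-1\}$ be the position of $v$. Let $j(v)$ be its position when the alphabet is ordered by $1<0$ instead. If $|v|<2n$, then
\[
i(v0)=i(v)+1,\qquad j(v1)=j(v)+1 .
\]
The words that begin with $v0$ occupy the $i$-positions from $i(v)+1$ to $i(v1)-1$. Symmetrically, those that begin with $v1$ occupy the $j$-positions from $j(v)+1$ to $j(v0)-1$. Put
\[
E_v=E_{i(v),j(v)},\qquad E_v^+=E_{i(v)+1,j(v)+1}.
\]

Now fix $\kappa\in\K$. With $(i,j)=(i(v),j(v))$, define
\[
(h_v,\phi_v)=(h^0_{ij},0)\ \text{ if }|v|<n,\qquad
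(h_v,\phi_v)=(h^\kappa_{ij},\phi^\kappa_{ij})\ \text{ if }|v|\ge n .
\]
Define indicator functions recursively by
\[
w_\emptyset=1,\qquad w_v^+=w_v\,\frac{1+h_v}2,\qquad w_{v0}=w_{v1}=w_v^+ .
\]
Then $E_vw_v=w_v$ and $E_v^+w_v^+=w_v^+$.

By \eqref{md}, the $h_v$, ordered by $i(v)$, are martingale differences for the filtration $\F_i\otimes\F_\infty$. They take only the values $\pm1$, so they are independent symmetric signs. Hence $Z_k=\sum_{|v|=k}w_v$ is a Galton--Watson process in which each individual has $0$ or $2$ children with equal probability. In particular,
\begin{equation}\label{Z}
\int Z_k=1,\qquad Z_{k+1}-Z_k=\sum_{|v|=k}w_vh_v .
\end{equation}
The numbers $\pi_k=|\{Z_k>0\}|$ satisfy $\pi_{k+1}=\pi_k-\pi_k^2/2$, so $1/\pi_{k+1}\ge1/\pi_k+1/2$. Thus
\begin{equation}\label{survive}
W=\{Z_n>0\}\quad\text{satisfies}\quad|W|\le2/n .
\end{equation}
The set $W$ is the same for all $\kappa\in\K$, and $w_v$ vanishes off $W$ when $|v|\ge n$.

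For each word $v$ of length $2n$, take the atoms of $\F_{i(v)}\otimes\F_{j(v)}$ on which $w_v=1$. Let $\RR$ be the family of all these rectangles. Then $\sum_{R\in\RR}\one_R=Z_{2n}$ and $\sum_{R\in\RR}|R|=1$. For $R=I\times I'$ put $\lambda_R^t=(z_I^t,z_{I'}^1)$ and $\lambda_R=\lambda_R^1$. Our basic measure is
\[
\sigma_\kappa=\frac1n\sum_{R\in\RR}|R|\,\delta_{\lambda_R}.
\]
The rectangle $R_{\lambda_R}$ is the interior of $R$, and $R\subset W$. Hence $[\sigma_\kappa]\ge1/2$.

Finally, for $t$ as in Lemma \ref{scales} and $u\in L^2(\T^2)$,
\begin{equation}\label{compare}
\sum_{R\in\RR}t|R|\,\bigl|P[u](\lambda_R^t)-\av{u}_R\bigr|^2\lesssim\|u\|_2^2 .
\end{equation}
To see this, replace the Poisson integral by the mean in one variable at a time. By \eqref{onegen}, the rectangles belonging to a word $v$ contribute at most a constant times
\[
\|(D^t_{m_{i(v)}}\otimes\mathrm{Id})u\|^2+\|(\mathrm{Id}\otimes D^1_{m_{j(v)}})u\|^2 .
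\]
The maps $i$ and $j$ are injective, so Lemma \ref{scales}(b) gives \eqref{compare}.

\section{Proof of main results}

We keep the notation of Section \ref{construction} and set
\[
a_v(u)=w_vE_v(h_vu),\qquad \Pi u=\sum_{|v|<2n}a_v(u)h_v,\qquad \Phi u=\sum_{|v|<2n}a_v(u)\phi_v .
\]
In each sum the terms are martingale differences for $\F_i\otimes\F_\infty$. The operator $\Pi$ is the orthogonal projection onto the span of the functions $aw_vh_v$ with $|v|<2n$ and $E_va=a$. In particular $\|\Pi u\|_2^2=\sum_{|v|<2n}\|a_v(u)\|_2^2$. By Lemma \ref{scales}(a),
\begin{equation}\label{close}
\|\PP\Pi-\Phi\|_{L^2\to L^2}\le2^{-n}.
\end{equation}
We first show that only $\Pi u$ can make the embedding large.

\begin{prop}\label{split}
For every $u\in L^2(\T^2)$,
\[
\sum_{R\in\RR}|R|\,|\av{u}_R|^2\le42\|u\|_2^2+8n\|\Pi u\|_2^2 .
\]
\end{prop}

\begin{proof}
Put $Q_k=\sum_{|v|=k}\int w_v|E_vu|^2$, so that the left side is $Q_{2n}$. Let $|v|<2n$ and let $v'$ be $v0$ or $v1$. Since $E_v^+E_{v'}=E_v^+$,
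\[
\int w_{v'}|E_{v'}u|^2=\int w_v^+|E_v^+u|^2+e_{v'},\qquad e_{v'}=\int w_v^+|(E_{v'}-E_v^+)u|^2 .
\]
Write $E_v^+u=E_vu+d_v$. Then $E_vd_v=E_vh_v=0$ and $E_v(h_vd_v)=E_v(h_vu)$. Adding the two children and expanding the square, we obtain
\begin{equation}\label{step}
\begin{split}
\sum_{v'}\int w_{v'}|E_{v'}u|^2={}&\int w_v|E_vu|^2+2\operatorname{Re}\int\overline{E_vu}\,a_v(u)\\
&+2\int w_v^+|d_v|^2+e_{v0}+e_{v1}.
\end{split}
\end{equation}
The second line contains only increments of $u$. We claim that its sum over all $v$ is at most $20\|u\|_2^2$.

Let $\Delta_i=E_{i+1,\infty}-E_{i,\infty}$ and $\Delta_j'=E_{\infty,j+1}-E_{\infty,j}$. We have the orthogonal decomposition
\[
d_v=E_{\infty,j(v)+1}\Delta_{i(v)}u+E_{i(v),\infty}\Delta'_{j(v)}u .
\]
As $i$ and $j$ are injective, $\sum_v\|d_v\|_2^2\le2\|u\|_2^2$.

Next, by the description of the two orders,
\[
(E_{v1}-E_v^+)u=\sum_{s\text{ begins with }v0}E_{\infty,j(v)+1}\Delta_{i(s)}u .
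\]
Here $i(s)\ge i(v)+1$, so the terms remain orthogonal after multiplication by $w_v^+$. Write $v\prec s$ if $v$ is a proper initial segment of $s$. Then
\begin{equation}\label{side}
\sum_ve_{v1}\le\sum_{s\in V}\sum_{v\prec s}\int w_v^+\,|E_{\infty,j(v)+1}\Delta_{i(s)}u|^2 .
\end{equation}
Fix $s$. For $v\prec s$, let $v'$ be the initial segment of $s$ of length $|v|+1$. Since $j(v')\ge j(v)+1$, \eqref{md} gives $E_{\infty,j(v)+1}w_{v'}^+=w_v^+/2$. The weight $w_v^+$ in \eqref{side} can therefore be replaced by $2(w_v^+-w_{v'}^+)$. These new weights are nonnegative, and their sum over $v\prec s$ telescopes to at most $2$. By Doob's inequality, the inner sum in \eqref{side} is at most
\[
2\int\sup_j|E_{\infty,j}\Delta_{i(s)}u|^2\le8\|\Delta_{i(s)}u\|_2^2 .
\]
Thus $\sum_ve_{v1}\le8\|u\|_2^2$. Exchanging the two variables and the two letters gives the same bound for $\sum_ve_{v0}$. This proves the claim.

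Let $Q=\max_{k\le2n}Q_k$. We sum \eqref{step} over the first $k$ generations, and use $Q_0\le\|u\|_2^2$ and the Cauchy--Schwarz inequality. The result is
\[
Q\le21\|u\|_2^2+2\Bigl(\sum_{k<2n}Q_k\Bigr)^{1/2}\|\Pi u\|_2
\le21\|u\|_2^2+\frac Q2+4n\|\Pi u\|_2^2 .\qedhere
\]
\end{proof}

\begin{prop}\label{key}
There is an absolute constant $\kappa_0\in(0,1/36]$ with the following property. Suppose that $\kappa\le\kappa_0$ and $n\ge e^{1/\kappa}$ for all $\kappa\in\K$. Then, for each $\kappa\in\K$:
\begin{itemize}
\item[(a)] There are linear operators $\mathcal D,\mathcal E$ such that, for $1<p,q<\infty$, every $f\in H^p(\D^2)$ equals $\mathcal Df+\mathcal Ef$ on the support of $\sigma_\kappa$, and
\[
\|\mathcal D\|_{L^q(\T^2;\ell^p)\to L^q(\sigma_\kappa;\ell^p)}\lesssim\kappa,\qquad
\|\mathcal E\|_{L^p(\T^2)\to L^p(\sigma_\kappa)}\lesssim\kappa^2 .
\]
\item[(b)] There is a holomorphic function $f_\kappa$ such that, for $0<p<\infty$,
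\[
\|f_\kappa\|_p^p\lesssim\frac1n,\qquad\int|f_\kappa|^p\,d\sigma_\kappa\gtrsim\frac{\kappa^p}n .
\]
\end{itemize}
Moreover, for $0<p\le2$,
\begin{equation}\label{aligned}
\int_{\T^2}\Bigl(\sum_{\kappa\in\K}|f_\kappa|^2\Bigr)^{p/2}\lesssim\frac{(\#\K)^{p/2}}n .
\end{equation}
\end{prop}

\begin{proof}
Let $1<q<\infty$. By \eqref{poisson}, both $|P[u](\lambda_R)|^{q/2}$ and $|\av{u}_R|^{q/2}$ are dominated by $\av{(Mu)^{q/2}}_R$. Proposition \ref{split}, applied to $(Mu)^{q/2}$, gives
\begin{equation}\label{harm}
\sum_{R\in\RR}|R|\bigl(|P[u](\lambda_R)|^q+|\av{u}_R|^q\bigr)\lesssim n\|u\|_q^q .
\end{equation}
Thus $P\colon L^q\to L^q(\sigma_\kappa)$ has norm $\lesssim1$. Being a positive operator, it has the same bound on $\ell^p$-valued functions.

(a) By \eqref{md}, $E_v(h_vu)=E_v(h_v\Delta_{i(v)}u)$. Hence
\[
|a_v(u)\phi_v|\le5\kappa\,E_{i(v),\infty}E_{\infty,j(v)}|\Delta_{i(v)}u| .
\]
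Apply \eqref{BS}: first Burkholder's inequality, then Stein's inequality in each variable, then Burkholder's inequality again. This shows that $\Phi$ has norm $\lesssim\kappa$ on $L^q(\ell^p)$ for all $1<p,q<\infty$. By duality, so does $\Phi^*$. Define
\[
\mathcal D=P\Phi^*,\qquad\mathcal E=P(\PP-\Phi^*).
\]
The decomposition of $f$ and the bound for $\mathcal D$ follow. We also have $\|\mathcal E\|_{L^q\to L^q(\sigma_\kappa)}\lesssim1$ for every $1<q<\infty$. For $q=2$ write
\[
\mathcal E=P(\mathrm{Id}-\Pi)\PP+P(\PP\Pi-\Phi)^* .
\]
The first term has norm $\lesssim n^{-1/2}$, by Proposition \ref{split} and \eqref{compare} with $t=1$. The second has norm $\lesssim2^{-n}$, by \eqref{close}. The Riesz--Thorin theorem now gives, for some $\theta=\theta(p)>0$,
\[
\|\mathcal E\|_{L^p\to L^p(\sigma_\kappa)}\lesssim n^{-\theta}\le e^{-\theta/\kappa}\lesssim\kappa^2 .
\]

(b) Let $G=Z_{2n}-1$. By \eqref{Z}, $G=\sum_{|v|<2n}w_vh_v$. So $G$ is real, has mean zero, and satisfies $\Pi G=G$ and $\|G\|_2^2=2n$. Since $\int Z_{2n}u=\sum_R|R|\av{u}_R$, H\"older's inequality and \eqref{harm} give, by duality,
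\begin{equation}\label{G}
\|G\|_r\lesssim n^{1-1/r},\qquad1<r<\infty .
\end{equation}
Put
\[
f_\kappa=\frac{\PP G}{\kappa n},\qquad
g_\kappa=\frac{\Phi G}{\kappa n}=\frac1{\kappa n}\sum_{n\le|v|<2n}w_v\phi_v .
\]
The function $g_\kappa$ vanishes off $W$, and $\|g_\kappa\|_2^2=\|\phi^\kappa\|_2^2/(\kappa^2n)$. By Lemma \ref{sign}, \eqref{close} and the inequality $\kappa^2n\ge2$,
\begin{equation}\label{fg}
\frac1{4n}\le\|g_\kappa\|_2^2\le\frac{25}n,\qquad\|f_\kappa-g_\kappa\|_2\le2^{-n}.
\end{equation}

Let $p\le2$, and consider a sum over any $K$ elements of $\K$. By H\"older's inequality and \eqref{survive},
\[
\int\Bigl(\sum|f_\kappa|^2\Bigr)^{p/2}\lesssim|W|^{1-p/2}\Bigl(\frac Kn\Bigr)^{p/2}+K^{p/2}2^{-np}\lesssim\frac{K^{p/2}}n .
\]
This proves \eqref{aligned}. With $K=1$ it also gives the bound for $\|f_\kappa\|_p$.

Let $p>2$. Then \eqref{G} gives $\|g_\kappa\|_p\lesssim n^{-1/p}$ and $\|f_\kappa-g_\kappa\|_{2p}\lesssim1/\kappa\le n$. By \eqref{fg} and H\"older's inequality, $\|f_\kappa-g_\kappa\|_p$ is exponentially small in $n$. So again $\|f_\kappa\|_p^p\lesssim1/n$.

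For the lower bound, note that
\[
\sum_R|R|\av{f_\kappa}_R=\int(1+G)f_\kappa=\frac{\|\PP G\|_2^2}{\kappa n}=\kappa n\|f_\kappa\|_2^2\ge\frac\kappa9 .
\]
By \eqref{compare}, replacing the means by the values $f_\kappa(\lambda_R)$ changes this sum by $O(n^{-1/2})$. If $\kappa_0$ is small enough, it follows that $f_\kappa$ has norm at least $\kappa/10$ in $L^1(n\sigma_\kappa)$. By (a), its norm in $L^2(n\sigma_\kappa)$ is $\lesssim\kappa\sqrt n\,\|f_\kappa\|_2\lesssim\kappa$. Since $n\sigma_\kappa$ is a probability measure, H\"older's inequality shows that the norm in $L^p(n\sigma_\kappa)$ is $\gtrsim\kappa$ for every $p>0$.
\end{proof}

A measure on $\D^2$ may be regarded as a measure on $\D^2\times\{0\}\subset\D^d$. This changes neither $C_p$ nor the weights $|R_\lambda|$. Indeed, restriction to $\D^2\times\{0\}$ is a contraction between the Hardy spaces, and the trivial extension is an isometry. We therefore carry out all constructions in the bidisc.

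\begin{proof}[Proof of Theorem \ref{main}]
(i) Testing on powers $f^k$ gives $C_{kp}(\mu)\le C_p(\mu)$ for every positive integer $k$. By Lemma \ref{interp}, $p\in\I(\mu)$ then implies $[p,\infty)\subset\I(\mu)$. So $\I(\mu)$ is one of the listed sets.

For the converse, let $\sigma_\kappa$ be as in Proposition \ref{key}. We claim that
\begin{equation}\label{twosided}
\kappa^p\lesssim C_p(\sigma_\kappa)\lesssim\kappa^\alpha,\qquad0<\alpha<p<\infty .
\end{equation}
The lower bound is part (b). For $p>1$, part (a) gives the upper bound even with $\alpha=p$. For $p\le1$, note that $C_s(\sigma_\kappa)\lesssim1$ for all $s>0$, by the last inequality in \eqref{poisson} and by \eqref{harm} with $q=2$. Lemma \ref{interp} gives $C_p(\sigma_\kappa)\lesssim\kappa^{2(p-s)/(2-s)}$ for $s<p$, and we take $s$ small.

For large $k$, let $\sigma^{(k)}$ be the measure obtained from $\K=\{2^{-k}\}$ and $n=n_k=\lceil\exp(2^k)\rceil$. Consider
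\begin{equation}\label{sum}
\mu=\sum_kc_k\sigma^{(k)},\qquad\text{for which}\qquad
\sup_kc_kC_p(\sigma^{(k)})\le C_p(\mu)\le\sum_kc_kC_p(\sigma^{(k)}).
\end{equation}
We make three choices of coefficients.
\begin{itemize}
\item Let $c_k=k^{-2}/C_{p_0}(\sigma^{(k)})$ with $p_0>0$. Then $p_0\in\I(\mu)$. For $p<\alpha<p_0$, \eqref{twosided} gives $C_p(\mu)\gtrsim k^{-2}2^{k(\alpha-p)}$ for all $k$. Hence $\I(\mu)=[p_0,\infty)$.
\item Let $c_k=k2^{kp_0}$ with $p_0\ge0$. By \eqref{twosided}, the series in \eqref{sum} converges for $p>p_0$, and its terms are unbounded for $p\le p_0$. Hence $\I(\mu)=(p_0,\infty)$.
\item Let $c_k=2^{k^2}$. Then $\mu$ is finite and $\I(\mu)=\emptyset$.
\end{itemize}

(ii) The choice $c_k=k$ gives $\I(\mu)=(0,\infty)$, while $[\mu]\ge k[\sigma^{(k)}]\ge k/2$ for all $k$. It remains to compare $[\mu]$ with $\sup_pC_p(\mu)$ for a general $\mu$.

Let $f\in H^p$ and let $u=|f|^{p/2}$ on $\T^d$. By \eqref{poisson} there is $c=c(d)$ such that
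\[
\{z\in\D^d:|f(z)|^{p/2}>c\tau\}\subset T(\{Mu>\tau\}),\qquad\tau>0 .
\]
Hence $\int|f|^pd\mu\le c^2[\mu]\,\|Mu\|_2^2$. This gives $C_p(\mu)\lesssim[\mu]$ uniformly in $p$.

Conversely, suppose that $\sup_pC_p(\mu)<\infty$, so that $\mu$ is finite. Let $X\subset T(\Omega)$ be compact. Choose $\lambda_1,\dots,\lambda_N\in X$ with $\max_j|k_{\lambda_j}|\ge1/2$ on $X$, and put $f=\sum_j\epsilon_jk_{\lambda_j}^{2/p}$. By \eqref{random}, $\EE|f|^p\ge1/4$ on $X$. On the torus,
\[
|f|^p\le N^p\max_j|k_{\lambda_j}|^2\lesssim N^p(M\one_\Omega)^2 .
\]
So $\mu(X)\lesssim N^pC_p(\mu)|\Omega|$, with a constant depending only on $d$. Let $p\to0$, and then take the supremum over $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noset}]
We first note that there is a constant $A$ such that
\begin{equation}\label{uniform}
\nu(E)\le A\,C_p(\nu)\,\gamma(E)
\end{equation}
for all nonzero Carleson measures $\nu$ and all $E$. Otherwise we could find $\nu_k$ and $E_k$ with $C_p(\nu_k)=2^{-k}$ and $\nu_k(E_k)>k\gamma(E_k)$. The Carleson measure $\sum_k\nu_k$ would then violate \eqref{setcond}.

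Let $\K$ consist of $K$ distinct powers of two, all at most $\kappa_0$. Take $n$ as in Proposition \ref{key}, and put
\[
\mu_K=\sum_{\kappa\in\K}\kappa^{-p}\sigma_\kappa .
\]
Its mass is at most $\sum_\kappa\kappa^{-p}e^{-1/\kappa}\lesssim1$. For $f=\sum_\kappa\epsilon_\kappa f_\kappa$, Proposition \ref{key} and \eqref{random} give
\[
\EE\int|f|^p\,d\mu_K\gtrsim\frac Kn,\qquad\EE\|f\|_p^p\lesssim\frac{K^{p/2}}n .
\]
Therefore
\begin{equation}\label{large}
C_p(\mu_K)\gtrsim K^{1-p/2}.
\end{equation}

Next we prove a weak type estimate that is uniform in $K$. Let $F=(F_j)$ be a finite family in $H^p$, and write $|F|=(\sum_j|F_j|^p)^{1/p}$. Fix $s\in(1,p)$. On the support of $\sigma_\kappa$,
\[
F=\mathcal EF+\mathcal D(F\one_{\{\kappa|F|>1\}})+\mathcal D(F\one_{\{\kappa|F|\le1\}}).
\]
Estimate the three terms in $L^p$, $L^s$ and $L^2$ by Proposition \ref{key}(a). This gives
\[
\sigma_\kappa(|F|>1)\lesssim\kappa^{2p}\int_{\T^2}|F|^p+\int_{\T^2}\min\{(\kappa|F|)^s,(\kappa|F|)^2\}.
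\]
Since $s<p<2$ and the $\kappa$ are distinct powers of two, we have $\sum_\kappa\kappa^{-p}\min\{(\kappa x)^s,(\kappa x)^2\}\lesssim x^p$ for $x\ge0$. So there is $B=B(p)$ such that
\begin{equation}\label{weak}
\mu_K(|F|>1)\le B\sum_j\|F_j\|_p^p .
\end{equation}

Now let $E$ be a Borel set with $\mu_K(E)>0$, and let $E_0$ be the finite set of atoms of $\mu_K$ in $E$. Consider the vectors $(|F(\lambda)|^p)_{\lambda\in E_0}$, where $F$ runs over the finite families with $\sum_j\|F_j\|_p^p<\mu_K(E)/B$. They form a convex set, because families can be rescaled and concatenated. By \eqref{weak}, this set does not meet $(1,\infty)^{E_0}$.

A linear functional separating the two sets has nonnegative coefficients. After normalization it is a probability measure $\nu$ on $E_0$ such that $\int|f|^pd\nu\le1$ whenever $\|f\|_p^p<\mu_K(E)/B$. In other words, $C_p(\nu)\le B/\mu_K(E)$. Since $\nu(E)=1$, \eqref{uniform} yields
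\[
\mu_K(E)\le AB\,\gamma(E).
\]

Choose $K_l$ with $2^{-l}K_l^{1-p/2}\to\infty$. The finite measure $\sum_{l\ge1}2^{-l}\mu_{K_l}$ satisfies \eqref{setcond}. By \eqref{large} it is not Carleson for $H^p$.
\end{proof}

\section{Carleson and interpolating sequences}

Parts (i) and (iii) of Theorem \ref{seq} follow from a single estimate, used with the exponent $p$ and with its conjugate, respectively.

\begin{prop}\label{tent}
Let $0<r<2$ and $b>1/r$. Let $\Omega\subset\T^d$ be open, let $X$ be a finite sequence in $T(\Omega)$, and put $\Sigma=\sum_{\lambda\in X}|R_\lambda|$. If $|\psi_\lambda|\le|k_\lambda|^b$ on $\T^d$, then
\[
\EE\Bigl\|\sum_{\lambda\in X}\epsilon_\lambda\psi_\lambda\Bigr\|_r^r\lesssim\Sigma^{r/2}|\Omega|^{1-r/2}.
\]
\end{prop}

\begin{proof}
By \eqref{random}, \eqref{poisson} and \eqref{FS}, the left side is $\lesssim\int(\sum_\lambda\one_{R_\lambda})^{r/2}$. The function $\sum_\lambda\one_{R_\lambda}$ vanishes off $\Omega$ and has integral $\Sigma$. Apply H\"older's inequality.
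\end{proof}

\begin{proof}[Proof of Theorem \ref{seq}]
In (i) and (iii), let $X$ be a finite part of $\Lambda$ lying in $T(\Omega)$, and let $\Sigma$ be as above. To obtain $[\mu_\Lambda]<\infty$, we must bound $\Sigma/|\Omega|$ independently of $X$ and $\Omega$.

(i) Sufficiency is contained in Theorem \ref{main}(ii). For necessity, take $f=\sum_{\lambda\in X}\epsilon_\lambda k_\lambda^{2/p}$. By \eqref{random}, $\EE|f(\lambda)|^p\ge1$ for $\lambda\in X$. Proposition \ref{tent} gives
\[
\Sigma\le\EE\int|f|^p\,d\mu_\Lambda\lesssim C_p(\mu_\Lambda)\,\Sigma^{p/2}|\Omega|^{1-p/2}.
\]
Since $p<2$, this is the required bound.

(iii) By the open mapping theorem there is $A$ such that all data $a\in L^p(\mu_\Lambda)$ can be interpolated by a function of norm at most $A\|a\|_{L^p(\mu_\Lambda)}$; see \cite[Section 2]{CD}. For each choice of the $\epsilon_\lambda$, take $f$ with $f(\lambda)=\overline{\epsilon_\lambda}$ on $X$ and $\|f\|_p\le A\Sigma^{1/p}$. Let $p'=p/(p-1)<2$. The Poisson formula gives
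\[
\Sigma=\sum_{\lambda\in X}\epsilon_\lambda|R_\lambda|f(\lambda)
=\int f\sum_{\lambda\in X}\epsilon_\lambda|k_\lambda|^2
\le A\Sigma^{1/p}\Bigl\|\sum_{\lambda\in X}\epsilon_\lambda|k_\lambda|^2\Bigr\|_{p'} .
\]
Divide by $\Sigma^{1/p}$, raise to the power $p'$, and average. Proposition \ref{tent} yields
\[
\Sigma\lesssim A^{p'}\Sigma^{p'/2}|\Omega|^{1-p'/2}.
\]
Hence $[\mu_\Lambda]<\infty$, and $\Lambda$ is a Carleson sequence for $H^p$.

(ii) Let $c_k$ be the coefficients in \eqref{sum} that produce the prescribed half-line, and let $\RR_k$ be the family of rectangles of $\sigma^{(k)}$. By \eqref{twosided}, $c_k\to\infty$ and $c_k/n_k\to0$. So for large $k$ there is $t_k\in\{1,2^{-1},\dots,2^{-n_k}\}$ with $t_k\le c_k/n_k<2t_k$. Put $\Lambda_k=\{\lambda_R^{t_k}:R\in\RR_k\}$. In $\mu_{\Lambda_k}$ the point $\lambda_R^{t_k}$ has mass $t_k|R|$.

Give $\RR_k$ the weights $t_k|R|$, and define
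\[
D_ku=\bigl(P[u](\lambda_R^{t_k})-P[u](\lambda_R)\bigr)_{R\in\RR_k}.
\]
By \eqref{compare}, used with $t=t_k$ and with $t=1$, these finite rank operators are uniformly bounded from $L^2(\T^2)$ to $\ell^2(\RR_k)$. They tend to zero strongly, since $\|D_ku\|\le2t_k^{1/2}\|u\|_\infty$.

By Lemma \ref{sparse} there is an infinite set $S$ such that $u\mapsto(D_ku)_{k\in S}$ is bounded from $L^2$ to the weighted $\ell^2$ space. As $t_k\to0$, we may also take the sets $\Lambda_k$, $k\in S$, to be disjoint. The same operator is clearly bounded from $L^\infty$ to $\ell^\infty$. Hence it is bounded from $L^p$ to the weighted $\ell^p$ space for all $p\ge2$.

Let $\Lambda=\bigcup_{k\in S}\Lambda_k$. For $p\ge2$ it follows that $\mu_\Lambda$ is Carleson for $H^p$ if and only if $\sum_{k\in S}t_kn_k\sigma^{(k)}$ is. Since $t_kn_k\cong c_k$ and $S$ is infinite, the argument after \eqref{sum} shows that this happens exactly for $p$ in the prescribed half-line.

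Finally, the rectangles $R_\lambda$, $\lambda\in\Lambda_k$, have total measure $t_k$, while their union has measure at most $2/n_k$ by \eqref{survive}. So $[\mu_\Lambda]\ge t_kn_k/2$ for all $k\in S$, and $[\mu_\Lambda]=\infty$. By part (i), no $p<2$ belongs to $\I(\mu_\Lambda)$.
\end{proof}

\end{document}
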